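\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{remark}[proposition]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\PP}{\mathbb P}
\newcommand{\cB}{\mathcal B}
\newcommand{\cU}{\mathcal U}
\newcommand{\de}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\ub}{\bar u}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\supp}{supp}

\title[Nonuniqueness with a smooth force]{Blow-up and nonuniqueness with a smooth force: branching of classical solutions to the 3D Euler equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

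\begin{document}

\begin{abstract}
We construct a $C^\infty_c$ force for which the 3D incompressible Euler equations, started from rest, have uncountably many finite energy solutions that are classical at every time but one. The solutions agree and are smooth until they blow up at a single point. Immediately afterwards they are of class $C^{1,\alpha}$ and pairwise distinct. Their vorticity is continuous in time with values in every $L^p$, $p<\infty$. In Vishik's theorem and its successors, the singularity responsible for nonuniqueness is prescribed in the force or in the datum. Here the flow creates it. The proof uses neither convex integration nor computer assistance.
\end{abstract}

\maketitle

\section{Introduction}

Consider a forced evolution equation $\de_tu+B(u,u)=f$, with $B$ symmetric and bilinear. If $u$ is a solution, then $u+w$ is a solution with the same force exactly when
\begin{equation}\label{eq:abs}
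\de_tw+2B(u+\tfrac12w,w)=0 .
\end{equation}
This is the linearized equation at the midpoint $u+\frac12w$. Golovkin's trick \cite{Gol}, recently revisited by Dolce and Mescolini \cite{DM}, reads \eqref{eq:abs} backwards: a nonzero solution of a linearized equation that vanishes at some time yields two solutions with a common force. Such a $w$ can exist only if the background is singular at that time. In \cite{DM} the background is an unstable self-similar profile, and the force inherits its singularity. This leaves open whether determinism can fail for regular inputs.
\begin{quote}
\textbf{Question:} Can smooth data and a smooth force produce two solutions that are classical both before and after they separate?
\end{quote}
We give a positive answer for the 3D Euler equations. In place of an unstable eigenvalue in self-similar variables we use the following \emph{minimal seed argument}. Take a solution $\ub$ with a smooth force that is singular only at $t=0$, a compact family of smooth modifications $\ub+v$ of it, and a barrier $\beta(t)>0$ that vanishes as $t\downarrow0$. Start \eqref{eq:abs} at a small positive time from a seed of size $\eps$, and let $\eps$ be the smallest size for which some $v$ allows $\|w\|$ to reach the barrier. Suppose that any $w$ touching the barrier early can be pushed across it by changing $v$ at later times. Then the minimal seed can only touch late. Sending the starting time to zero gives a nontrivial $w$ with $w(0)=0$.

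\subsection{Nonuniqueness and blow-up in perfect fluids}
The equations we study are
\begin{equation}\label{eq:Euler}
\de_tu+u\cdot\nabla u+\nabla p=f,\qquad \dv u=0 .
\end{equation}
In the plane, solutions with bounded vorticity are unique \cite{Yud}. Vishik showed that this fails for unbounded vorticity, using self-similar instability in the spirit of Jia and \v Sver\'ak \cite{JS}. Other proofs are in \cite{ABCD,CFMS}, and in \cite{DM} for a pair of solutions.

\begin{theorem}[\cite{Vis,ABCD}]\label{th:vishik}
Let $2<p<\infty$. On $\R^2$ there is a force with $\curl f\in L^1_t(L^1\cap L^p)$ for which \eqref{eq:Euler} has uncountably many solutions starting from rest, with finite energy and vorticity in $L^\infty_t(L^1\cap L^p)$.
\end{theorem}

The force has since been removed by Coiculescu \cite{Coi}, Choi \cite{Choi}, and Hou, Qin, Song and Zhang \cite{HQSZ}, for data with unbounded vorticity. For Leray--Hopf solutions of the Navier--Stokes equations, the forced result \cite{ABC} was likewise followed by the unforced ones \cite{HWY,HQSZ2}. In all these theorems the datum or the force lies outside the local well-posedness theory. The same is true of the wild data for admissible weak solutions in \cite{DS,CZZ}. The Navier--Stokes solutions of \cite{CDP} do have smooth data, but they branch off a flow that stays regular, so they cannot satisfy the energy inequality.

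A separate line of work shows that three-dimensional flows create singularities. Blow-up was proved by Elgindi \cite{Elg} for $C^{1,\alpha}$ data and by Chen and Hou \cite{CH} for smooth data in a cylinder. C\'ordoba and Mart\'inez-Zoroa \cite{CMZ1,CMZ2} developed a method in which each layer of a forced solution amplifies the next. Multiscale constructions of this kind now give blow-up with a smooth force for the Boussinesq system \cite{AB} and from smooth data for the unforced Euler equations \cite{OAI,ABCo}. These theorems stop at the singular time. To our knowledge, no blow-up of \eqref{eq:Euler} was known to admit two classical continuations.

\subsection{The minimal seed argument in the 3D Euler equations}
We need three ingredients.

The first is a flow that blows up and then recovers. It is a sum of nested wave packets, each supported where the previous ones are exactly linear. A shear of size $A$ in a frame rotating at rate $g$ amplifies a transverse wave at a rate of order $\sqrt{Ag}$. When $A$ is large, a rotation that is tiny in $C^\infty$ can therefore raise the next wave to a much larger shear and later lower it again. We switch the waves on one at a time as $t\uparrow0$, and off in the opposite order for $t>0$. Nested waves, high order correctors and steering by a small force are ideas from the multiscale constructions cited above, and the underlying exact solutions are the Kelvin waves of \cite{CC}. We have to add the return to a classical solution.

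The second ingredient is a gap between two growth rates. For $t>0$ the flow is locally close to a parallel shear. Short waves grow only polynomially on a shear, while its inflection points carry exponentially growing modes. As a result, a perturbation that touches an exponential barrier has controlled frequency. This is a quantitative form of Vishik's description of the essential spectrum \cite{Vis96}, and gaps of this type are a standard tool in nonlinear instability \cite{FSV,BGS}.

The third ingredient prevents cancellations. Two tiny smooth pulses give \emph{any} perturbation of controlled frequency a component along a growing mode. The first pulse makes it emit a quadrupole field through the pressure, and the second converts this field into the mode. Linking modes by flat coefficients goes back to counterexamples to unique continuation \cite{Plis}.

\begin{remark}
Golovkin's trick would put $w\cdot\nabla w$ into the force. Our background has only finite regularity for $t>0$, so this term need not be smooth. We therefore solve the nonlinear equation \eqref{eq:abs}. In return we get a continuum of solutions for one force, as in Theorem \ref{th:vishik}.
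\end{remark}

\subsection{Main result}
We place the initial time at $t=-1$ and the singular time at $t=0$.

\begin{theorem}\label{th:main}
Let $0<\alpha<\frac12$. There are $t_*>0$, a force $f\in C^\infty_c((-1,1)\times\R^3)$, and solutions $u^\kappa$, $\kappa\in[0,1]$, of \eqref{eq:Euler} on $[-1,t_*]\times\R^3$ with $u^\kappa(-1)=0$, such that:
\begin{itemize}
\item[i)] $u^\kappa\in C([-1,t_*];W^{1,p}(\R^3))$ for all $2\le p<\infty$, with vorticity supported in a fixed ball;
\item[ii)] for $t<0$ the solutions coincide and are smooth and compactly supported, and $\|\nabla u^\kappa(t)\|_{L^\infty}\to\infty$ as $t\uparrow0$;
\item[iii)] $u^\kappa\in L^\infty_{\rm loc}((0,t_*];C^{1,\alpha}(\R^3))$, and $u^\kappa(t)\ne u^{\kappa'}(t)$ whenever $\kappa\neq\kappa'$ and $0<t\le t_*$.
\end{itemize}
\end{theorem}

By i), the solutions are uniformly $C^\gamma$ for every $\gamma<1$, satisfy \eqref{eq:Euler} almost everywhere, and obey the local energy balance across $t=0$. Hence neither the global nor the local energy inequality excludes any of them. Uniqueness holds once $\nabla u\in L^1_tL^\infty_x$, so i) cannot include $p=\infty$. In the plane the statement is false, by global regularity.

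\begin{remark}
The force is used in an essential way, both before and after $t=0$. We do not claim an unforced version, nor $C^\infty$ regularity for $t>0$. Besides standard harmonic analysis and spectral theory, the proof relies on two classical facts: local well-posedness in H\"older spaces, and the linear instability of the sinusoidal shear flow.
\end{remark}

In Section \ref{sec:branch} we state the properties of the background flow and deduce Theorem \ref{th:main}. Section \ref{sec:background} constructs that flow.

\section{A direct approach to branching}\label{sec:branch}

We fix $\alpha\in(0,\frac12)$. We write $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ for the norm and inner product of $L^2(\R^3)$, $\|\cdot\|_\gamma$ for the H\"older norm of noninteger order $\gamma$, and $\PP$ for the Leray projector. We set $(a\otimes b)x=(b\cdot x)a$, $a\odot b=a\otimes b+b\otimes a$ and $(\nabla V)_{ij}=\de_jV_i$. A vector is \emph{horizontal} if it is orthogonal to $e_3$.

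\subsection{The background flow and the controls}
Let $L_0$ be large and define
\[
L_{n+1}=e^{L_n^{1/4}},\qquad A_n=e^{L_n^{1/2}},\qquad \ell_n=e^{-L_n^{3/4}},\qquad \lambda_n=e^{L_n}.
\]
The $n$-th wave will have maximal shear $A_n$, width $\ell_n$ and frequency $\lambda_n$. Writing $X_n\lll Y_n$ for $\log X_n=o(\log Y_n)$, we have
\begin{equation}\label{eq:scales}
2^n\lll\lambda_{n-1}\lll L_{n+1}\lll A_n\lll\ell_n^{-1}\lll\lambda_n,\qquad e^{A_{n-2}}\lll A_n .
\end{equation}
The symbol $o(1)$ always refers to $n\to\infty$ with the number of derivatives fixed. Let
\[
t_n=2^{-n},\qquad I_n=[t_{n+1},t_n],\qquad \bar t_n=\tfrac34t_n\quad(n\ge1),\qquad \bar t_0=1 .
\]
Let $\varrho(x)=c\,e^{-1/x-1/(1-x)}$ on $(0,1)$, extended by zero, with $\int\varrho=1$. A periodic profile $F$ and a constant $\sigma>0$ are fixed in Lemma \ref{lem:shear} below, independently of all other choices.

\begin{proposition}\label{prop:bg}
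On $[-1,1]$ there are a smooth path of rotations $Q(t)$ with $|\dot Q|\le1$ and smooth divergence-free fields $R,u_0,u_1,\dots$ with the following properties. The $u_n$ are supported in $B_1$, while $R$ is supported in $B_2$ and equals $\dot QQ^Tx$ on $B_1$. Set
\[
\ub_{\le m}=R+\sum_{n\le m}Qu_n(t,Q^Tx),\qquad \ub=\lim_{m\to\infty}\ub_{\le m},\qquad \ub_{>m}=\ub-\ub_{\le m}.
\]
Then $\ub\in C([-1,1];W^{1,p})$ for all $p<\infty$, $\ub$ is smooth for $t<0$, and $\|\nabla\ub(t)\|_{L^\infty}\to\infty$ as $t\uparrow0$. It solves \eqref{eq:Euler} with a force $\bar f\in C^\infty([-1,1]\times\R^3)$ supported in $B_2$. Both $\ub$ and $\bar f$ vanish near $t=-1$. Moreover, for large $n$:
\begin{itemize}
\item[a)] If $t\in I_n$ and $m\ge n$, then $\ub_{\le m}$ solves \eqref{eq:Euler} with a force within $\lambda_{m+1}^{-1}$ of $\bar f$ in $C^2_x$.
\item[b)] The field $u_n$ is supported in $|x|\le\ell_n^{1/2}$, and $\|u_n\|_{C^k_{t,x}}\le\lambda_n^{k-1+o(1)}$. For $t\ge\bar t_n+L_n^{-5}$ we have $\|u_n(t)\|_{C^k}\le\lambda_n^{k-3/2+o(1)}$.
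\item[c)] For $0\le t\le\bar t_{n-1}$ and $\ell_{n+1}^{1/2}<|x|<\ell_n^2$,
\begin{equation}\label{eq:model}
\sum_mu_m=(G_{n-1}\cdot x)\,e_3+\lambda_n^{-1}F(\lambda_n\xi_n\cdot x)\,b_n(t).
\end{equation}
Here $\xi_n\in\{e_1,e_2\}$, and $G_{n-1}$ is constant and horizontal with $|G_{n-1}|\le2A_{n-1}$. The amplitude satisfies $b_n\perp\xi_n$, $b_n/|b_n|=e_3+o(1)$ and $-CL_n^6\le\frac{d}{dt}\log|b_n|\le0$. We have $|b_n|=A_n$ for $t\le\bar t_n$ and $|b_n|\le1$ for $t\ge\bar t_n+L_n^{-5}$.
\item[d)] Put $a(t)=A_{n-1}+|b_n(t)|$ on $I_n$. Then $\|\nabla\ub\|_{L^\infty}\le Ca$. Fix $H$, let $I\subset I_n$ be an interval with $\int_Ia\le2H$, and let $x(t)$ be a curve with $|\dot x-\ub(t,x)|\le\lambda_n^{-2}$ on $I$. Then there are constant vectors $e\perp G$, with $|e|=1$ and $|G|\le C$, such that
\[
\nabla\ub(t,x(t))=a(t)\,(e\otimes G+o(1))\quad\text{on }I,
\]
uniformly in the interval and the curve. The constant $C$ depends only on $F$.
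\end{itemize}
\end{proposition}

The proof is given in Section \ref{sec:background}. Our barrier is
\begin{equation}\label{eq:beta}
\beta(t)=\exp\Big(-\sigma\int_t^{1/2}a\Big),\qquad\text{so that}\qquad \beta\le\exp(-\sigma2^{-n-1}A_{n-1})\ \text{ on }I_n .
\end{equation}
The bound holds because $a\ge A_{n-1}$ on $[t_n,\bar t_{n-1}]$. We work on $(0,t_*]$, where $t_*=t_{n_*}$ and $n_*$ is chosen last, as large as needed.

\begin{definition}\label{def:controls}
For $n\ge n_*$ let $r_n=\lambda_n^{-n}$ and $\delta_n=\lambda_n^{-n^3}$. Divide $I_n$ into equal \emph{slots} of length $h_n\in[\lambda_n^{-n^2},2\lambda_n^{-n^2}]$. The class $\mathfrak V$ of \emph{controls} consists of the fields $v$ that vanish for $t\notin(0,t_*)$ and, on each slot $[t',t'+h_n]\subset I_n$, have the form
\[
v(t,x)=\delta_n\,\varrho\big((t-t')/h_n\big)V(x).
\]
The field $V$ may be chosen independently in each slot, subject to
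\begin{equation}\label{eq:V}
\dv V=0,\qquad \supp V\subset\{r_n\le|x|\le2\},\qquad \|V\|_{C^k}\le c_kr_n^{-k-4}\quad(k\ge0).
\end{equation}
The $c_k$ are large constants depending only on a fixed even mollifier $\varphi\in C_c^\infty(B_1)$.
\end{definition}

For $v\in\mathfrak V$, the field $\ub+v$ solves \eqref{eq:Euler} with the force
\[
f_v=\bar f+\de_tv+\dv(v\otimes v+\ub\odot v).
\]
On $I_n$ the supports of $v$ and $\ub_{>n}$ are disjoint. So $v$ and $f_v-\bar f$ are smooth there, with $C^k_{t,x}$ norms at most $C_k\delta_n(r_nh_n)^{-C_k}$, which tends to zero. Thus $f_v$ is smooth across $t=0$, the set $\mathfrak V$ is compact in $C^\infty$, and $v\mapsto f_v$ is continuous into $C^\infty$. By \eqref{eq:scales} and \eqref{eq:beta}, on $I_n$ both $\beta$ and $\lambda_{n+1}^{-1}$ are smaller than any fixed power of $\delta_n$ when $n$ is large.

We recall the classical local theory \cite[Chapter 7]{BCD}. For a $C_c^\infty$ force and divergence-free data in $L^2\cap C^{1,\gamma}$, $0<\gamma<1$, equation \eqref{eq:Euler} has a unique local solution in $C_tL^2\cap L^\infty_tC^{1,\gamma}$, which persists as long as its Lipschitz norm is bounded. By b), this applies to $\ub(t)$ for $t>0$ and $\alpha<\gamma<\frac12$. The resulting solutions are continuous in time in $C^{1,\alpha}$.

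Fix a divergence-free $w_0\in C_c^\infty(B_1)$ with $\|w_0\|=1$. For $j>n_*$, $v\in\mathfrak V$ and $0\le\eps\le\beta(t_j)$, define $w=w_{j,v,\eps}$ by requiring that $\ub+v+w$ solve \eqref{eq:Euler} with force $f_v$ for $t\ge t_j$, that is,
\begin{equation}\label{eq:w}
\de_tw+\PP\dv\big((\ub+v+\tfrac12w)\odot w\big)=0,\qquad w(t_j)=\eps w_0 .
\end{equation}

\begin{proposition}\label{prop:reg}
The solution $w$ exists until $t_*$ or until the first time at which $\|w\|=2\beta$. Up to that time, for $t\in I_n$,
\begin{equation}\label{eq:reg}
\|w\|_{1+\alpha}\le C\beta^\theta,\qquad \|w\|_\alpha\le\lambda_n^{C}\beta,\qquad \supp\curl w\subset\overline B_{2+r_n}.
\end{equation}
The constants $C$ and $\theta>0$ do not depend on $j,v,\eps$ or $n_*$.
\end{proposition}

\begin{theorem}\label{th:touch}
Let $j$ and $\eps$ be such that $\|w_{j,v,\eps}\|\le\beta$ on $[t_j,t_*]$ for every $v\in\mathfrak V$. Then $\|w_{j,v,\eps}\|<\beta$ on $[t_j,t_*/2]$ for every $v\in\mathfrak V$.
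\end{theorem}

These two statements are proved in Sections \ref{sec:split} and \ref{sec:control}. We first show that they imply the main result.

\begin{proof}[Proof of Theorem \ref{th:main}]
Fix $j>n_*$. Let $Z(v,\eps)\in[0,2]$ be the maximum of $\|w\|/\beta$ up to the stopping time of Proposition \ref{prop:reg}. Until then the solutions $\ub+v+w$ are Lipschitz uniformly in $(v,\eps)$. The $L^2$ stability estimate therefore shows that $Z$ is continuous on the compact set $\mathfrak V\times[0,\beta(t_j)]$. Also $Z(v,0)=0$ and $Z(v,\beta(t_j))\ge1$.

Let $\eps_j>0$ be the least $\eps$ with $\max_vZ(v,\eps)\ge1$, and let $v_j$ attain this maximum. By continuity, $Z(v,\eps)\le1$ for all $v$ and all $\eps\le\eps_j$. There is a time $\tau_j$ with $\|w_{j,v_j,\eps_j}(\tau_j)\|=\beta(\tau_j)$, and Theorem \ref{th:touch} gives $\tau_j\in[t_*/2,t_*]$. For each $\kappa\in[0,1]$, the intermediate value theorem provides $\eps\in[0,\eps_j]$ such that $w_j^\kappa=w_{j,v_j,\eps}$ satisfies $\|w^\kappa_j(\tau_j)\|=\kappa\beta(\tau_j)$.

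Pass to a subsequence, independent of $\kappa$, along which $v_j\to v\in\mathfrak V$ and $\tau_j\to\tau$. By \eqref{eq:w} and \eqref{eq:reg}, the $w^\kappa_j$ are bounded in $C^{1,\alpha}$ and equicontinuous in time. They are harmonic outside $B_3$ and bounded in $L^2$, hence $O(|x|^{-2})$ uniformly. For each $\kappa$, a further subsequence thus converges in $C_{\rm loc}((0,t_*];L^2\cap C^1)$. The limit $w^\kappa$ solves the equation in \eqref{eq:w} with the control $v$, obeys \eqref{eq:reg}, and satisfies
\[
\|w^\kappa\|\le\beta\ \text{ on }(0,t_*],\qquad \|w^\kappa(\tau)\|=\kappa\beta(\tau).
\]
In particular $w^\kappa\to0$ in $L^2\cap C^{1,\alpha}$ as $t\downarrow0$. Extend it by zero to $t\le0$ and set $u^\kappa=\ub+v+w^\kappa$. These fields solve \eqref{eq:Euler} with the single force $f_v$, which we cut off after $t_*$. They have the regularity stated in i)--iii), and they differ at time $\tau$. Lipschitz solutions are unique forward and backward in time, so they differ throughout $(0,t_*]$.
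\end{proof}

\subsection{The adjoint operator and two linear estimates}
We estimate $w$ by testing it against solutions of adjoint equations. For divergence-free $V$ and $\psi$ let
\[
\cB_V\psi=\PP\big((\nabla\psi+\nabla\psi^T)V\big)=\PP\big(V\cdot\nabla\psi-(\nabla V)^T\psi\big).
\]
If $z$ is divergence-free, then $\langle z,\cB_V\psi\rangle=\int(V\odot z):\nabla\psi$. Hence
\begin{equation}\label{eq:dual}
\de_tz+\PP\dv(V\odot z)=\PP\mathsf f\quad\Longrightarrow\quad \tfrac{d}{dt}\langle z,\psi\rangle=\langle z,\de_t\psi+\cB_V\psi\rangle+\langle\mathsf f,\psi\rangle .
\end{equation}
On a linear flow $M(t)x$, and in the presence of a Coriolis acceleration $J(t)u$ with $J$ skew, a wave $B(t)e^{i\xi(t)\cdot x}$ evolves by the Kelvin system
\begin{equation}\label{eq:Kelvin}
\dot\xi=-M^T\xi,\qquad \dot B=-(M-J)B+\frac{\xi\cdot(2M-J)B}{|\xi|^2}\,\xi .
\end{equation}
This system preserves $\xi\cdot B$. Our first lemma says that short waves grow slowly on a shear.

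\begin{lemma}\label{lem:short}
Let $C_*>0$, and let $\Xi_0$ be a divergence-free field with $\widehat\Xi_0\in C_c^\infty(\R^3\setminus\{0\})$. There is $C$ such that for every $H\ge2$ the following holds with some $\eta=\eta(H)>0$. Let $M(\tau)$, $0\le\tau\le\tau_1\le2H$, be traceless and within $\eta$ of a constant matrix $e\otimes G$, with $e\perp G$, $|e|=1$, $|G|\le C_*$. Then the solution of $\de_\tau\Xi+\cB_{Mx}\Xi=0$, $\Xi(\tau_1)=\Xi_0$, is a Schwartz field with all moments zero, and
\[
\int(1+|x|)^3(|\Xi|+|\nabla\Xi|)\,dx\le H^{C}\qquad\text{on }[0,\tau_1].
\]
\end{lemma}

\begin{proof}
Let $\mathcal K$ be the propagator on $\R^3$ of the equation for $B$ in \eqref{eq:Kelvin}, with $J=0$. By duality, $\widehat\Xi(\tau,\xi(\tau))$ is the projection of $\mathcal K(\tau_1,\tau)^T\widehat\Xi_0(\xi(\tau_1))$ on $\xi(\tau)^\perp$. So $\widehat\Xi\in C_c^\infty(\R^3\setminus\{0\})$.

Suppose first that $M=e\otimes G$. Then $\xi$ is affine in $\tau$, and $|\xi(\tau)|/|\xi(\tau')|\le CH$ for all $\tau,\tau'$. The amplitude equation reads
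\[
\dot B=-(G\cdot B)\big(e-2(e\cdot\xi)|\xi|^{-2}\xi\big),
\]
so $|\xi|^2\,G\cdot B$ is constant and $|\mathcal K|\le CH^3$. By Duhamel's formula, each derivative of $\mathcal K$ with respect to the frequency is also bounded by a power of $H$. The same is then true of each Schwartz seminorm of $\Xi$. For fixed $H$ these seminorms depend continuously on $M\in L^\infty$, uniformly on bounded sets, which gives the general case.
\end{proof}

Next we consider a periodic shear $F(s)e_3$, where $s=\xi\cdot y$ and $\xi\in\{e_1,e_2\}$. On fields $e^{ik\cdot y}\Psi(s)$ with $\Psi:\T\to\mathbb C^3$, the projector $\PP$ acts as a Fourier multiplier $\PP_k$. It projects the $l$-th coefficient of $\Psi$ on $(k+l\xi)^\perp$, and it is analytic in $k$ near $k_0e_3$ for any $k_0>0$. At $k=k_0e_3$, the operator $\cB_{Fe_3}$ becomes
\[
\mathcal A=\PP_{k}\big(ik_0F-F'\,\xi\otimes e_3\big)\PP_{k} .
\]
It is the adjoint of the linearized Euler operator. We use the classical fact that, for $F=\sin$, there is $k_0\in(0,1)$ for which the linearized operator has an eigenvalue with positive real part \cite{MS,FSV}.

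\begin{lemma}\label{lem:shear}
There are an odd $F\in C^\infty(\T)$ with $F(s)=s$ near $0$, constants $\sigma,\eta,C>0$, and a unit vector $\Psi_0=\PP_{k_0e_3}\Psi_0\in H^5(\T)$ with the following property. If $\de_\tau\Psi=(\mathcal A+\mathcal E(\tau))\Psi$, with $\|\mathcal E\|_{H^5\to H^5}\le\eta$ and $\|\Psi(0)-\Psi_0\|_{H^5}\le\eta$, then
\[
\|\Psi(\tau')\|_{H^5}\le Ce^{-4\sigma(\tau-\tau')}\|\Psi(\tau)\|_{L^2}\qquad(0\le\tau'\le\tau).
\]
\end{lemma}

\begin{proof}
The difference $\PP_k-(I-\xi\otimes\xi)$ gains one derivative. So $\mathcal A$ is multiplication by $ik_0F(I-\xi\otimes\xi)$ plus an operator gaining one derivative. Its spectrum in $\{\operatorname{Re}z>0\}$ therefore consists of isolated eigenvalues of finite multiplicity, with the same generalized eigenfunctions in $L^2$ and in $H^5$. As an operator on $L^2$, $\mathcal A$ depends continuously on $F\in C^1$. We can thus choose $F$ as stated, close to $\sin$, so that an unstable eigenvalue persists.

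Choose $\sigma>0$ such that the line $\operatorname{Re}z=4\sigma$ avoids the spectrum and has an eigenvalue to its right, with eigenfunction $\Psi_0$. Split $\Psi=\Psi_++\Psi_-$ along this line. There are $\gamma>0$ and equivalent norms on the two spectral subspaces of $H^5$ for which
\[
\de_\tau|\Psi_+|\ge(4\sigma+\gamma)|\Psi_+|-C\eta|\Psi|,\qquad \de_\tau|\Psi_-|\le(4\sigma-\gamma)|\Psi_-|+C\eta|\Psi| .
\]
For small $\eta$, the cone $|\Psi_-|\le|\Psi_+|$ contains $\Psi(0)$ and is invariant, and in it $\de_\tau|\Psi_+|\ge4\sigma|\Psi_+|$. Finally, $|\Psi_+|\le C\|\Psi\|_{L^2}$, because the spectral projection has finite rank and is bounded on $L^2$.
\end{proof}

\subsection{High and low frequency splitting}\label{sec:split}
Given $H\ge2$, divide each $I_n$, $n\ge n_*$, into \emph{windows} on which $H\le\int a\le2H$.

\begin{lemma}\label{lem:window}
There are $C_0,C_1\ge1$, independent of $H$, such that the following holds for $n\ge n(H)$. Let $I=[t',t'']$ be contained in a window of $I_n$, and assume $\|w\|_{1+\alpha}\le\delta_n$ on $I$. Consider either of the cases
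\begin{itemize}
\item[i)] $\gamma=\alpha$, $z=w$, $\mathsf e=0$, and $m=n$; if $t'\ge\bar t_n+L_n^{-5}$ we also allow $m=n-1$;
\item[ii)] $\gamma=1+\alpha$, $m\ge n$, $z=w+\ub_{>m}$, and $\mathsf e=\lambda_{m+1}^{-1}$.
\end{itemize}
Then
\[
\sup_I\|z\|_\gamma\le H^{C_0}\|z(t')\|_\gamma+\lambda_m^{C_1}\sup_I\|z\|+\mathsf e .
\]
\end{lemma}

\begin{proof}
Let $U=\ub_{\le m}+v$, so that $\|U\|_{C^3}\le\lambda_m^3$. By \eqref{eq:w} and Proposition \ref{prop:bg} a),
\[
\de_tz+\PP\dv((U+\rho)\odot z)=\PP\mathsf f,\qquad \|\mathsf f\|_{C^2}\le\mathsf e,
\]
with $\rho=\ub_{>m}+\frac12w$ in case i) and $\rho=\frac12z$ in case ii). In both cases $\|\rho\|_{1+\alpha}\le1$, by b).

Fix $\hat t\in I$, a point $\hat x$, and $l\ge0$. Since $z$ is divergence-free, each component of the Littlewood--Paley piece $\Delta_lz(\hat t,\hat x)$ equals $\langle z(\hat t),2^{3l}\Xi_0(2^l(\cdot-\hat x))\rangle$ for a fixed $\Xi_0$ as in Lemma \ref{lem:short}. Let $x(t)$ be the trajectory through $(\hat t,\hat x)$ of $U+\rho$ in case i), and of $U+z$ in case ii). Then $|\dot x-\ub|\le|v|+|w|\le\lambda_n^{-2}$. Put
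\[
y=x-x(t),\qquad z_0=z(t,x(t)),\qquad M(t)=\nabla U(t,x(t))=\nabla\ub(t,x(t))+O(1).
\]
By d), Lemma \ref{lem:short} applies to $M/a$ in the time variable $\int a\,dt$. With its solution $\Xi$, the field $\psi=2^{3l}\Xi(t,2^ly)$ solves $\de_t\psi+\cB_{\dot x+My}\psi=0$. So \eqref{eq:dual} gives
\[
\tfrac d{dt}\langle z,\psi\rangle=\langle\mathsf f,\psi\rangle+\int(E_1+E_2):\nabla\psi,\qquad E_1=\big(U-U(t,x(t))-My\big)\odot z,
\]
where $E_2=(\rho-\rho(t,x(t)))\odot z$ in case i) and $E_2=(z-z_0)\otimes(z-z_0)$ in case ii).

Polynomials do not contribute to the integral. Let $k=0$ in case i) and $k=1$ in case ii). By Taylor's formula, up to polynomials in $y$,
\[
|E_1|\le C\lambda_m^3\|z\|_{C^k}|y|^{k+2},\qquad |E_2|\le C\|z\|_\gamma|y|^{\gamma+1}.
\]
Integrating in time and using the vanishing moments of $\Xi$, we obtain
\[
2^{l\gamma}|\Delta_lz(\hat t,\hat x)|\le H^{C}\Big(\|z(t')\|_\gamma+|I|\sup_I\big(\mathsf e+\|z\|_\gamma+\lambda_m^3\|z\|_{C^k}\big)\Big).
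\]
The frequencies below $1$ are bounded by $C\|z\|$. Bernstein's inequality gives $\lambda_m^3\|z\|_{C^k}\le\|z\|_\gamma+\lambda_m^{C}\|z\|$. Since $|I|\le2H/A_{n-1}\to0$, the terms $|I|\sup_I\|z\|_\gamma$ can be absorbed.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:reg}]
Set $\theta=(\frac12-\alpha)/(4C_1)$ and fix $H$ with $H^{C_0}\le\frac12e^{\sigma\theta H}$. Across a window, $\beta$ increases by a factor between $e^{\sigma H}$ and $e^{2\sigma H}$. We assume $\|w\|\le2\beta$ and bootstrap the bound $\|w\|_{1+\alpha}\le\beta^{\theta/2}$, which implies the hypothesis of Lemma \ref{lem:window}.

On a window of $I_n$ starting at $t'$, let $m$ be the largest integer with $\lambda_m^{2C_1}\beta(t')\le1$. Then $m\ge n$ by \eqref{eq:beta}. By b) and the maximality of $m$,
\[
\|\ub_{>m}\|_{1+\alpha}+\lambda_m^{C_1}\|\ub_{>m}\|+\lambda_{m+1}^{-1}\le\lambda_{m+1}^{-2C_1\theta}\le\beta(t')^\theta,\qquad \lambda_m^{C_1}\|w\|\le C\beta(t')^{1/2}.
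\]
Case ii) of the lemma gives $\|w\|_{1+\alpha}\le H^{C_0}\|w(t')\|_{1+\alpha}+C\beta(t')^\theta$ on the window. So the values $q_i$ of $\|w\|_{1+\alpha}/\beta^\theta$ at successive endpoints satisfy $q_{i+1}\le\frac12q_i+C$. They start below $C$, and the first bound in \eqref{eq:reg} follows. For large $n_*$ it improves the bootstrap assumption, and it also prevents breakdown of the solution.

Now let $q_i$ be the values of $\|w\|_\alpha/\beta$. Case i) gives $q_{i+1}\le\frac12q_i+2\lambda_m^{C_1}$. If $q_i\le5\lambda_n^{C_1}$ at the start of $I_n$, this persists through $I_n$. In the last quarter of $I_n$ we may take $m=n-1$. That quarter contains at least $c2^{-n}A_{n-1}\gg L_n$ windows, so $q_i\le5\lambda_{n-1}^{C_1}$ at the end of $I_n$. Induction starting at $t_j$ proves the second bound.

Outside $B_2$ there is no force and no initial vorticity, and the velocity is $w$. It has size at most $r_n$ up to time $t_n$. A particle outside $\overline B_{2+r_n}$ has therefore never entered $\overline B_2$, and it carries no vorticity.
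\end{proof}

\subsection{Constructing the control}\label{sec:control}
We prove Theorem \ref{th:touch} in five steps. Suppose that, for some control, $\|w(\hat t)\|=\beta(\hat t)$ at a time $\hat t\le t_*/2$. We will modify the control after $\hat t$ so that $\|w\|$ exceeds $\beta$, contrary to the hypothesis.

\medskip
\textbf{Step 1: the times.} Take the first two consecutive slots $[T_0,T_1]$, $[T_1,T_2]$ with $T_0\ge\hat t$ that lie in a common $I_n$. At most three slots meet $(\hat t,T_0)$, so $\int_{\hat t}^{T_2}a=o(1)$. The energy estimate $|\frac d{dt}\log\|w\||\le Ca$ then gives
\begin{equation}\label{eq:start}
\tfrac12\beta_0\le\|w(T_0)\|\le\beta_0,\qquad \|w(T_0)\|_\alpha\le\lambda_n^C\beta_0,\qquad\text{where }\beta_0=\beta(T_0).
\end{equation}
We drop the index from $r_n,h_n,\delta_n$. The wave that will amplify $w$, and the number of its turnover times, are
\[
(m,N)=\begin{cases}(n,\ L_n^2)&\text{if }|b_n(T_2)|\ge L_n^3A_{n-1},\\ (n-1,\ A_{n-1}/L_n)&\text{otherwise.}\end{cases}
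\]
Define $T_3$ by $\int_{T_2}^{T_3}|b_m|=N$.

In the first case, c) shows that $T_3-T_2\le2/(L_nA_{n-1})$ and that $|b_n|$ loses at most half its size on $[T_2,T_3]$. In the second case $T_3-T_2=1/L_n$. Moreover $T_2>\bar t_n$ in that case, so $\int_{T_2}^{T_3}|b_n|\le L_n^{-2}A_{n-1}+1=o(N)$. In both cases $T_3<\min(t_*,\bar t_{n-1})$, and
\begin{equation}\label{eq:N}
\begin{gathered}
L_n^2\le N\le A_{n-1}/L_n,\qquad \beta(T_3)\le e^{2\sigma N}\beta_0,\\
|G_{m-1}|(T_3-T_2)=o(1),\qquad 1+|G_{m-1}|=o(|b_m|)\ \text{ on }[T_2,T_3].
\end{gathered}
\end{equation}

\medskip
\textbf{Step 2: an adjoint wave packet.} We claim that for every $x_2$ with $|x_2|=\ell_m^3$ there is a real divergence-free field $\psi$ on $[T_2,T_3]$ such that
\begin{equation}\label{eq:packet}
\begin{gathered}
\supp\psi(T_2)\subset B(x_2,\lambda_m^{-3/4}),\qquad \|\psi(T_2)\|=1,\qquad \|\psi(T_3)\|\le Ce^{-4\sigma N},\\
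\|\psi(t)\|_{H^k}\le C\lambda_m^k\quad(k\le4),\qquad \|\de_t\psi+\cB_{\ub}\psi\|\le\exp(-\lambda_m^{1/9}).
\end{gathered}
\end{equation}
Use the rotating variable $y=\lambda_mQ^Tx$, and rotate vectors accordingly. Write $M=e_3\otimes G_{m-1}$, $b=b_m$, $\xi=\xi_m$ and $J=-2Q^T\dot Q$. Where \eqref{eq:model} holds for the index $m$, the adjoint equation is
\begin{equation}\label{eq:adjmodel}
\de_t\psi+U\cdot\nabla\psi-(\nabla U)^T\psi-J\psi=\nabla q,\qquad U=My+F(\xi\cdot y)\,b .
\end{equation}
We first solve it on all of $\R^3$. Let $\dot k=-M^Tk$. The field $e^{ik(t)\cdot y}\Psi(t,\xi\cdot y)$ is a divergence-free solution if $\Psi(T_3)=\PP_{k(T_3)}\Psi_0$ and
\[
-\de_t\Psi=\Big[\PP_{k(t)}\big(i(b\cdot k)F-F'\,\xi\otimes b-M^T-J\big)-\de_t\PP_{k(t)}\Big]\PP_{k(t)}\Psi .
\]
Call this solution $\Psi_{\mathsf k}$, where $\mathsf k=k(T_2)$ ranges over a small fixed ball around $k_0e_3$. By \eqref{eq:N}, the operator on the right is $|b|(\mathcal A+\mathcal E)$ with $\|\mathcal E\|\le\eta$. Lemma \ref{lem:shear}, with $\tau=\int_t^{T_3}|b|$, gives
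\[
\|\Psi_{\mathsf k}(t)\|_{H^5}\le C\exp\Big(-4\sigma\int_{T_2}^t|b|\Big)\|\Psi_{\mathsf k}(T_2)\|_{L^2}.
\]
In addition, $\mathsf k\mapsto\Psi_{\mathsf k}(t)\in H^5$ is analytic and bounded by $e^{CN}$ on a fixed complex neighbourhood of the ball.

Let $\zeta\neq0$ be a cutoff of Gevrey class $2$ supported in the ball. Let $\dot y(t)=My(t)$, with $y(T_2)$ the point corresponding to $x_2$. Since $k(t)\cdot y(t)$ is constant,
\[
\tilde\psi(t,y)=\int\zeta(\mathsf k)\,e^{ik(t)\cdot(y-y(t))}\,\Psi_{\mathsf k}(t,\xi\cdot y)\,d\mathsf k
\]
solves \eqref{eq:adjmodel}. By Plancherel's theorem, $\tilde\psi$ obeys the same $H^5$--$L^2$ estimate on $\R^3$, and $\|\tilde\psi(T_2)\|\ge c$. Its frequencies stay away from zero, so $\tilde\psi=\curl\Theta$ for a packet $\Theta$ of the same form. The integrands are Gevrey in $\mathsf k$. Hence $\Theta$, $\tilde\psi$ and their first derivatives in $(t,y)$ are bounded by $A_m\exp(CN-c|y-y(t)|^{1/2})$.

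Replace $\tilde\psi$ by $\curl(\chi\Theta)$, where $\chi$ is a cutoff to $|y-y(t)|\le\lambda_m^{1/4}$. Since $N\le A_{n-1}\le\lambda_m^{o(1)}$, this creates an error $\exp(-c\lambda_m^{1/8})$ in \eqref{eq:adjmodel}. The centre moves by $o(|y(T_2)|)$, so the new field is supported where \eqref{eq:model} holds. We return to the variable $x$, take the real or the imaginary part, and normalize. This gives \eqref{eq:packet}.

\medskip
\textbf{Step 3: the first pulse.} In this step and the next, $w$ means $w(T_0)$. By \eqref{eq:reg}, $w$ is harmonic and square integrable outside $B_{2+r}$. Expanding in spherical harmonics, we see that it has zero mean on $\de B_{2+r}$ and that $\|w\|\le C\sup_{B_{2+r}}|w|$. So its oscillation on $B_{2+r}$ is at least $c\beta_0$.

Let $\varphi_r=r^{-3}\varphi(\cdot/r)$. Since $r^\alpha\|w\|_\alpha=o(\beta_0)$ by \eqref{eq:start}, the oscillation of $w*\varphi_r$ on the shell $2r\le|x|\le2-r$ is also at least $c\beta_0$. At some point $x_1$ of the shell, the traceless matrix $D=\nabla(w*\varphi_r)(x_1)$ therefore satisfies $|D|\ge c\beta_0$.

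For a skew matrix $\Omega$ of norm one, $V_1=\Omega\nabla\varphi_r(\cdot-x_1)$ satisfies \eqref{eq:V}, and
\[
\int V_1\odot w=D\Omega-\Omega D^T .
\]
Let $S$ be the traceless part of this matrix. We can choose $\Omega$ so that $|S|\ge c|D|\ge c\beta_0$. By compactness, it suffices to check that $D=0$ if $S=0$ for all $\Omega$. Let $\nu$ be the axis of $\Omega$. As $\nu\cdot(D\Omega-\Omega D^T)\nu=0$, the condition $S=0$ forces $D\Omega=\Omega D^T$, and then $\Omega D^T\nu=0$. So every $\nu$ is an eigenvector of $D^T$, and the traceless matrix $D$ vanishes.

Set $W=-\PP\dv(V_1\odot w)$. Outside $B(x_1,r)$,
\[
W=\nabla\Delta^{-1}\dv\dv\big(V_1\odot(w-w(x_1))\big).
\]
The tensor in parentheses has $L^1$ norm at most $Cr^{\alpha-1}\|w\|_\alpha$. Freezing the Newtonian kernel, we get for $y=x-x_1$ with $|y|\ge2r$
\[
W=\nabla P(y)+O\big(r^\alpha\|w\|_\alpha|y|^{-5}\big),\qquad P(y)=-\frac3{4\pi}\frac{Sy\cdot y}{|y|^5},\qquad |\nabla P(y)|\ge c\frac{|Sy|}{|y|^5}.
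\]
Inscribe a regular tetrahedron in the sphere $|x|=d$, where $d=\ell_m^3$. Three of its vertices are at distance at least $d/2$ from $x_1$. Their differences span a plane, and the norm of a traceless symmetric matrix is controlled by its action on any plane. So one of these vertices, which we call $x_2$, satisfies $|S(x_2-x_1)|\ge cd|S|$. Let $E=\nabla P(x_2-x_1)$. Since $d^{-1}=\lambda_m^{o(1)}$, we conclude that
\begin{equation}\label{eq:W}
|E|\ge c\,d\,\beta_0,\qquad |W-E|\le\lambda_m^{-2/3}|E|\quad\text{on }B(x_2,2\lambda_m^{-3/4}).
\end{equation}

\medskip
\textbf{Step 4: the second pulse.} Take $\psi$ from Step 2 for this $x_2$, and write $\psi_2=\psi(T_2)$ and $e=E/|E|$. The field $V_2=\de_e\psi_2*\varphi_r$ satisfies \eqref{eq:V}. Poincar\'e's inequality gives $\|\de_e\psi_2\|\ge c\lambda_m^{3/4}$, while $\|\nabla\psi_2\|\le C\lambda_m$ and $\|V_2-\de_e\psi_2\|\le1$. By \eqref{eq:W},
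\begin{equation}\label{eq:couple}
\langle w,\cB_{V_1}\cB_{V_2}\psi_2\rangle=\int(V_2\odot W):\nabla\psi_2
=|E|\Big(\langle V_2,\de_e\psi_2\rangle+O\big(\lambda_m^{1/3}\|V_2\|\big)\Big)\ge c\lambda_m^{3/2}|E|\ge\beta_0 .
\end{equation}

For $\iota\in\{0,1\}^2$ define $v^\iota\in\mathfrak V$ as follows. It agrees with the original control up to $T_0$, uses $\iota_1V_1$ and $\iota_2V_2$ in our two slots, and vanishes after $T_2$. Let $w^\iota$ be the corresponding solution of \eqref{eq:w}. Then $w^\iota(T_0)=w$, and $\|w^\iota\|\le\beta$ by hypothesis.

Let $\cU_i^{\iota_i}$ be the backward propagator of $\de_t\phi+\cB_{\ub_{\le n}+v^\iota}\phi=0$ across the $i$-th slot. The coefficients are bounded by $r^{-C}$ in $C^5$, and $hr^{-C}\to0$. By energy estimates, the propagators within a slot are bounded on $H^k$ for $k\le4$, and they differ from the identity by $O(hr^{-C})$ as maps $H^{k}\to H^{k-1}$. Duhamel's formula gives
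\[
\big\|(\cU_i^1-\cU_i^0)\phi-\delta h\,\cB_{V_i}\phi\big\|_{H^k}\le\delta h^2r^{-C}\|\phi\|_{H^{k+2}},\qquad k=0,2 .
\]
Together with \eqref{eq:couple}, this yields
\[
\sum_\iota(-1)^{\iota_1+\iota_2}\langle w,\cU_1^{\iota_1}\cU_2^{\iota_2}\psi_2\rangle
=\langle w,(\cU_1^1-\cU_1^0)(\cU_2^1-\cU_2^0)\psi_2\rangle\ge\tfrac12(\delta h)^2\beta_0 .
\]
On the other hand, \eqref{eq:dual} and \eqref{eq:reg} give
\[
\big|\langle w^\iota(T_2),\psi_2\rangle-\langle w,\cU_1^{\iota_1}\cU_2^{\iota_2}\psi_2\rangle\big|
\le C\lambda_n\beta_0\sup_{[T_0,T_2]}\|\ub_{>n}+\tfrac12w^\iota\|_{L^\infty}\le\delta^4\beta_0 .
\]
Since $h^2\gg\delta$, one of the four controls satisfies
\begin{equation}\label{eq:seed}
|\langle w^\iota(T_2),\psi(T_2)\rangle|\ge\delta^3\beta_0 .
\end{equation}

\medskip
\textbf{Step 5: amplification.} On $[T_2,T_3]$ this control vanishes. By \eqref{eq:dual}, \eqref{eq:packet}, \eqref{eq:N} and \eqref{eq:beta},
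\[
\Big|\frac d{dt}\langle w^\iota,\psi\rangle\Big|\le\beta(T_3)\Big(e^{-\lambda_m^{1/9}}+C\lambda_m^3\beta(T_3)\Big)\le\beta_0\exp(-\sigma2^{-n-2}A_{n-1})\le\delta^4\beta_0 .
\]
Combining this with \eqref{eq:seed}, we find
\[
\tfrac12\delta^3\beta_0\le\|w^\iota(T_3)\|\,\|\psi(T_3)\|\le Ce^{-2\sigma N}\beta_0 .
\]
But $\delta^3=e^{-3n^3L_n}$ and $N\ge L_n^2$, so this is impossible for large $n$. Theorem \ref{th:touch} is proved. \qed

\section{Construction of the background flow}\label{sec:background}

It remains to prove Proposition \ref{prop:bg}. Given a smooth skew matrix $J(t)$, let $\dot Q=-\frac12QJ$ and $Q(-1)=I$. Let $\chi\in C_c^\infty(B_2)$ be radial, with $0\le\chi\le1$ and $\chi=1$ on $B_1$, and set $R=\chi\dot QQ^Tx$. If $u$ is supported in $B_1$, then $\tilde u=R+Qu(t,Q^Tx)$ satisfies
\begin{equation}\label{eq:frame}
\de_t\tilde u+\tilde u\cdot\nabla\tilde u=\de_tR+R\cdot\nabla R+Q\,\mathcal N(u)(t,Q^Tx),\qquad \mathcal N(u)=\de_tu+u\cdot\nabla u-Ju .
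\end{equation}
So we need $\mathcal N(\sum u_n)$ to be smooth up to a gradient. We first choose $J$ and the leading amplitudes, and then localize the waves.

Let $\xi_n=e_1$ for even $n$ and $\xi_n=e_2$ for odd $n$. Set $G_n=\sum_{m\le n}A_m\xi_m$. For $n\ge1$ let $\bar A_n=G_{n-1}\cdot\xi_{n-1}\in[A_{n-1},2A_{n-1}]$, and prescribe the growth rate
\[
\mu_n(t)=L_n^7\,\varrho\big(L_n^5(t+\bar t_n)\big)-\tfrac12L_n^6\,\varrho\big(L_n^5(t-\bar t_n)\big).
\]
Define a small angle $\vartheta_n(t)$ and a rotation rate $g_n(t)$ by
\[
\bar A_n\sin\vartheta_n\cos\vartheta_n=\mu_n,\qquad g_n=-\dot\vartheta_n-\bar A_n\sin^2\vartheta_n,
\]
and put
\[
J_n=g_n\,(\xi_{n-1}\otimes e_3-e_3\otimes\xi_{n-1}),\qquad J=\sum_{n\ge1}J_n .
\]
Each $J_n$ is supported in the interior of $I_n\cup(-I_n)$, and
\begin{equation}\label{eq:J}
\|J_n\|_{C^k}\le C_kL_n^{C_k}/A_{n-1}.
\end{equation}
By \eqref{eq:scales}, $J$ is smooth, and $|J|\le1$ if $L_0$ is large.

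Let $M_0=e_3\otimes G_0$. Given $M_{n-1}$ on $[-t_n,1]$, solve $\dot\Phi_n=M_{n-1}\Phi_n$ with $\Phi_n(0)=I$. Let $(\xi_n(t),b_n(t))$ solve \eqref{eq:Kelvin} with
\begin{equation}\label{eq:coef}
M=M_{n-1},\qquad J\ \text{replaced by}\ J^{(n)}=\sum_{k\le n+1}J_k,
\end{equation}
and with data $(\xi_n,A_ne_3)$ at $t=0$. Thus $\xi_n(t)=\Phi_n^{-T}\xi_n$. Set $M_n=M_{n-1}+b_n\otimes\xi_n(t)$. Finally, let $\mathsf m_n(t)=|b_n(t)|/A_n$ for $t\le0$ and $\mathsf m_n(t)=1$ for $t\ge0$.

\begin{lemma}\label{lem:ode}
If $L_0$ is large, the following holds for all $n\ge1$. On $[-t_n,\bar t_{n-1}]$ we have $M_{n-1}=e_3\otimes G_{n-1}$, $\xi_n(t)=\xi_n$, and
\begin{equation}\label{eq:b}
b_n=A_n\exp\Big(\int_0^t\mu_n\Big)(\cos\vartheta_n\,e_3-\sin\vartheta_n\,\xi_{n-1}).
\end{equation}
On $[-t_n,1]$ we have $|\Phi_n^{\pm1}|\le A_n$, and every solution $B\perp\xi_n(t)$ of \eqref{eq:Kelvin}, \eqref{eq:coef} satisfies
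\begin{equation}\label{eq:prop}
|B(t)|\le A_n^2\lambda_n^{1/2}\,\frac{\mathsf m_n(t)}{\mathsf m_n(t')}\,|B(t')|\qquad(t'\le t).
\end{equation}
For $t\ge\bar t_n+L_n^{-5}$ we have $|b_n|\le A_n^2\lambda_n^{-1/2}$. Moreover, $\|M_n\|_{C^k}\le A_n^{C_k}$.
\end{lemma}

\begin{proof}
We argue by induction on $n$ and consider three time ranges.

\emph{The range $[-t_n,\bar t_{n-1}]$.} Here $b_m=A_me_3$ for all $1\le m<n$. So $M_{n-1}=e_3\otimes G_{n-1}$ and $\xi_n(t)$ is constant. Write $B=X\xi_{n-1}+Ye_3$. The vector $J_{n+1}B$ is parallel to $\xi_n$ and drops out of \eqref{eq:Kelvin}, which becomes
\[
\dot X=g_nY,\qquad \dot Y=-(\bar A_n+g_n)X .
\]
Substitution verifies \eqref{eq:b}. Thus $|b_n|$ first increases from $A_ne^{-L_n^2}$ to $A_n$, and then decreases to $A_n\lambda_n^{-1/2}$.

In an orthonormal frame whose first vector is $b_n/|b_n|$, this traceless system is triangular. Its diagonal entries are $\pm\mu_n$ and its remaining entry is $O(A_{n-1})$. The minimum of $|b_n|$ on an interval is attained at an endpoint. So the propagator from $t'$ to $t$ is bounded by
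\[
CA_{n-1}\max\Big(\frac{|b_n(t)|}{|b_n(t')|},\frac{|b_n(t')|}{|b_n(t)|}\Big)\le A_n\lambda_n^{1/2}\,\frac{\mathsf m_n(t)}{\mathsf m_n(t')} .
\]
For $n=1$ this covers all times. For $n\ge2$ we now show that the forward propagator on $[\bar t_{n-1},1]$ is bounded by $A_n$.

\emph{The range $[\bar t_{n-1},\bar t_{n-1}+L_{n-1}^{-5}]$.} Here the parent wave is being switched off. Since $\xi_{n-2}=\xi_n$, we have
\[
M_{n-1}=e_3\otimes G+\dot\varsigma\,\xi_n\otimes\xi_{n-1},
\]
where
\[
G=G_{n-2}+|b_{n-1}|\cos\vartheta_{n-1}\,\xi_{n-1},\qquad \varsigma(t)=\int_{\bar t_{n-1}}^t|b_{n-1}|\,|\sin\vartheta_{n-1}| .
\]
Hence $\xi_n(t)=\xi_n-\varsigma\xi_{n-1}$. Put $\xi^\perp=\xi_{n-1}+\varsigma\xi_n$, $X=B\cdot\xi^\perp$ and $Y=B\cdot e_3$. Then \eqref{eq:Kelvin} gives
\[
\dot X=g_{n-1}\varsigma\,Y,\qquad \dot Y=-\frac{(G+g_{n-1}\xi_n)\cdot\xi^\perp}{1+\varsigma^2}\,X .
\]
Let $x=L_{n-1}^5(t-\bar t_{n-1})$. Since $\frac d{dt}|b_{n-1}|=-\bar A_{n-1}\cos\vartheta_{n-1}\,\dot\varsigma$, we have
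\[
c\,\frac{A_{n-1}}{A_{n-2}}\int_0^x\varrho\le\varsigma\le C\,\frac{A_{n-1}}{A_{n-2}} .
\]
The upper bound gives $|\dot Y|\le CA_{n-1}(1+\varsigma)^{-2}|X|$.

Next, $|g_{n-1}|\le|\varrho'(x)|+\varrho(x)$. The right side is at most $Cx^{-4}\int_0^x\varrho$, and it is at most $1/A_{n-1}$ when $x\le1/L_{n-1}$. With the lower bound on $\varsigma$, this shows that $|g_{n-1}|\le A_{n-2}^2A_{n-1}^{-1}(1+\varsigma)$. As $\varsigma$ is nondecreasing, the quantity
\[
\mathcal Q=\frac{A_{n-1}}{A_{n-2}}\frac{|X|}{(1+\varsigma)^2}+|Y|
\]
satisfies $\dot{\mathcal Q}\le CA_{n-2}\mathcal Q$. It is comparable to $|B|$ up to a power of $A_{n-1}$.

\emph{Later times.} By the induction hypothesis $|M_{n-1}|\le2A_{n-2}$, and Gr\"onwall's inequality applies.

By \eqref{eq:scales}, the last two ranges together contribute at most $A_{n-1}^Ce^{CA_{n-2}}\le A_n$. This proves \eqref{eq:prop} and the bound on $b_n$. The same bound holds for $\Phi_n^{\pm1}$, because in the first two ranges $M_{n-1}$ is strictly triangular in the basis $\xi_{n-1},\xi_n,e_3$. Differentiating \eqref{eq:Kelvin} gives $\|M_n\|_{C^k}\le(A_n+\|M_{n-1}\|_{C^k})^{C_k}$. The last claim follows, since $\log A_n/\log A_{n-1}\to\infty$.
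\end{proof}

We now localize each wave by an expansion of high order.

\begin{lemma}\label{lem:wkb}
For $n\ge1$ there are smooth $u_n,p_n,f_n$, supported in $\{t>-t_n,\ |x|\le\ell_n^{1/2}\}$, with $\dv u_n=0$ and
\begin{equation}\label{eq:un}
\de_tu_n+M_{n-1}x\cdot\nabla u_n+(M_{n-1}-J^{(n)})u_n+u_n\cdot\nabla u_n+\nabla p_n=f_n,\qquad \|f_n\|_{C^k_{t,x}}\le\lambda_n^{-2+o(1)} .
\end{equation}
They satisfy $\|u_n\|_{C^k_{t,x}}\le\lambda_n^{k-1+o(1)}$. For $t\ge-t_n$,
\begin{equation}\label{eq:lead}
u_n=\lambda_n^{-1}\chi(\Phi_n^{-1}x/\ell_n)\,F(\lambda_n\xi_n(t)\cdot x)\,b_n+u_n',\qquad \|u_n'\|_{C^k_{t,x}}\le\lambda_n^{k-3/2+o(1)},
\end{equation}
and $u_n'=0$ when $t\ge-\bar t_n$ and $|x|\le\ell_n^2$.
\end{lemma}

\begin{proof}
We drop the index $n$ and write $M=M_{n-1}$, $J=J^{(n)}$, $\xi=\xi_n(t)$. The variables $y=\Phi^{-1}x/\ell$ and $s=\lambda\xi\cdot x$ are constant along the flow of $Mx$. On functions of $(t,y,s)$ we have $\nabla=\lambda\xi\de_s+D$, where $D=\ell^{-1}\Phi^{-T}\nabla_y$.

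We look for $u\sim\sum_{q\ge1}\lambda^{-q}U_q$ and $p\sim\sum_{q\ge1}\lambda^{-q-1}P_q$, with profiles that are periodic with zero mean in $s$. With $U_0=P_0=0$, we impose
\begin{align}
\xi\cdot U_q&=\nu_q:=-\de_s^{-1}D\cdot U_{q-1},\label{eq:div}\\
(\de_t+M-J)U_q+\xi\,\de_sP_q&=-DP_{q-1}-\big(N_q-\overline{N_q}\big).\label{eq:mom}
\end{align}
Here the bar is the mean in $s$, and
\[
N_q=\sum_{i+j=q}U_i\cdot DU_j+\sum_{i+j=q+1}\nu_i\,\de_sU_j .
\]
Since $\nu_1=0$, the right sides of \eqref{eq:div} and \eqref{eq:mom} involve only profiles of order less than $q$.

Take $U_1=\chi(y)F(s)b(t)$. For $q\ge2$ write $U_q=\nu_q\xi/|\xi|^2+B$ with $B\perp\xi$. The part of \eqref{eq:mom} orthogonal to $\xi$ is the Kelvin equation for $B$, with a known source orthogonal to $\xi$ and with $(y,s)$ as parameters. We solve it with $B(-t_n)=0$. For each $q\ge1$, the part of \eqref{eq:mom} along $\xi$ then defines $P_q$.

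All profiles are supported in $|y|\le2$, hence in $|x|\le2A_n\ell\le\ell^{1/2}$. On $|y|\le1$, the profiles $U_1$ and $P_1$ do not depend on $y$, so the higher ones vanish there. The region $|y|\le1$ contains $|x|\le\ell^2$.

By Lemma \ref{lem:ode}, all coefficients and their time derivatives are bounded by $\lambda^{o(1)}$. We claim that for fixed $q$ and $k$
\begin{equation}\label{eq:profiles}
|\de^k_{t,y,s}U_q|+|\de^k_{t,y,s}P_q|\le\mathsf m(t)\,\lambda^{(q-1)/2+o(1)} .
\end{equation}
This is clear for $q=1$. If it holds below order $q$, then $\nu_q$ and the right side of \eqref{eq:mom} are bounded, with their derivatives, by $\mathsf m(t)\lambda^{(q-2)/2+o(1)}$, because $\mathsf m\le1$. Duhamel's formula and \eqref{eq:prop} cost one factor $\lambda^{1/2+o(1)}$. Derivatives in $(y,s)$ commute with the equation, and time derivatives are read off from it. This proves \eqref{eq:profiles}.

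To make the velocity exactly divergence-free, define $\Theta_0=0$ and
\[
\Theta_q=-|\xi|^{-2}\de_s^{-1}\,\xi\times(U_q-D\times\Theta_{q-1}).
\]
By induction and \eqref{eq:div}, $\xi\cdot(D\times\Theta_{q-1})=\nu_q$ and $\xi\times\de_s\Theta_q+D\times\Theta_{q-1}=U_q$. The $\Theta_q$ also obey \eqref{eq:profiles}. Let $\omega(t)$ be a cutoff at scale $t_n$ that vanishes for $t\le-\frac78t_n$ and equals $1$ for $t\ge-\bar t_n$. Set
\[
u_n=\omega\curl\sum_{q\le K}\lambda^{-q-1}\Theta_q=\omega\Big(\sum_{q\le K}\lambda^{-q}U_q+\lambda^{-K-1}D\times\Theta_K\Big),\qquad p_n=\omega\sum_{q\le K}\lambda^{-q-1}P_q .
\]
We let $K=K_n\to\infty$ so slowly that $K_n\le L_n$ and the $o(1)$ in \eqref{eq:profiles} is uniform for $q,k\le K_n$. Each derivative in $(t,x)$ costs at most $\lambda^{1+o(1)}$. This gives the bounds on $u_n$ and $u_n'$.

The residual $f_n$ consists of three kinds of terms.
\begin{itemize}
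\item The terms due to $\omega$ occur while $\mathsf m=e^{-L_n^2}$, so they are smaller than any power of $\lambda^{-1}$ in each $C^k$.
\item The terms of order greater than $K$ are bounded by $\lambda^{k-K/2+o(1)}$ in $C^k$.
\item The means $\sum_{2\le q\le K}\lambda^{-q}\overline{N_q}$ have size $\lambda^{-2+o(1)}$. They do not depend on $s$, so each derivative costs only $\lambda^{o(1)}$.
\end{itemize}
This proves \eqref{eq:un}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:bg}]
Let $u_0$ be a smooth divergence-free field supported in $B_1$ that vanishes near $t=-1$ and equals $M_0x$ on $B_{1/2}$ for $t\ge-\frac12$. Take $u_n$ from Lemma \ref{lem:wkb} for $n\ge1$. Since $F(s)=s$ near $0$, we have $u_m=(b_m\otimes\xi_m(t))x$ for $|x|\le\lambda_m^{-2}$ and $t\ge-\bar t_m$. Hence $\sum_{m<n}u_m=M_{n-1}x$ near the support of $u_n$, and \eqref{eq:un} telescopes to
\begin{equation}\label{eq:tele}
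\mathcal N\Big(\sum_{n\le m}u_n\Big)+\nabla\sum_{1\le n\le m}p_n=\mathcal N(u_0)+\sum_{1\le n\le m}\Big(f_n-\sum_{k\ge n+2}J_ku_n\Big).
\end{equation}
The series $\sum f_n$ converges in $C^\infty$. So does $\sum_k\sum_{n\le k-2}J_ku_n$: by \eqref{eq:J}, its $k$-th term is bounded in $C^l$ by $C_l(L_k\lambda_{k-2})^{C_l}/A_{k-1}$, which is summable by \eqref{eq:scales}.

By \eqref{eq:lead},
\begin{equation}\label{eq:grad}
\nabla u_n=\mathsf c_n\,b_n\otimes\xi_n(t)+O(\lambda_n^{-1/2+o(1)}),\qquad \mathsf c_n=\chi(\Phi_n^{-1}x/\ell_n)\,F'(\lambda_n\xi_n(t)\cdot x).
\end{equation}
Thus $\|\nabla u_n\|_{L^p}\le CA_n\ell_n^{3/(2p)}$, and $\sum u_n$ converges in $C([-1,1];W^{1,p})$ for every $p<\infty$. Passing to the limit in \eqref{eq:tele} and using \eqref{eq:frame}, we see that $\ub$ solves \eqref{eq:Euler} with a smooth force $\bar f$. For $t<0$ the sum is locally finite. For $t\in-I_n$, its gradient at the origin maps $\xi_{n-1}$ to $\bar A_ne_3$, which proves the blow-up.

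On $I_n$ only $J_n$ is nonzero. So for $m\ge n$ the forces of $\ub$ and $\ub_{\le m}$ differ by the rotated sum $\sum_{k>m}f_k$, which gives a). Properties b) and c) follow from \eqref{eq:lead} and Lemma \ref{lem:ode}.

For d), note that on $I_n$, in the rotating frame, \eqref{eq:grad} gives
\[
\nabla\sum_mu_m=\mathsf c_{n-1}A_{n-1}\,e_3\otimes\xi_{n-1}+\mathsf c_n\,b_n\otimes\xi_n+O(A_{n-2}).
\]
In particular $|\nabla\ub|\le Ca$. Let $m\in\{n-1,n\}$. The function $\mathsf c_m$ is transported by $M_{m-1}x$, and $|\nabla\mathsf c_m|\le\lambda_m^{1+o(1)}$. Since $b_m\perp\xi_m$, \eqref{eq:lead} gives $|u_m\cdot\nabla\mathsf c_m|\le\lambda_m^{-1/2+o(1)}$. On the support of $\mathsf c_m$, a curve as in d) has velocity $M_{m-1}x+u_m+O(\lambda_m^{-2})$ in the rotating frame. Therefore $|\frac d{dt}\mathsf c_m|\le1$ along the curve.

The interval $I$ has length at most $2H/A_{n-1}$. So $\mathsf c_{n-1}$, $\mathsf c_n$, $Q$ and $\log|b_n|$ all vary by $o(1)$ on it. Since $b_n/|b_n|=e_3+o(1)$, property d) holds with
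\[
e=Qe_3,\qquad G=a^{-1}Q\big(\mathsf c_{n-1}A_{n-1}\xi_{n-1}+\mathsf c_n|b_n|\xi_n\big),
\]
both evaluated at the initial point of the curve.
\end{proof}

\end{document}
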